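\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{Rigid curves of arbitrary degree and bounded genus\\
on every Calabi--Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\addtocounter{section}{-1}
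\maketitle

\begin{abstract}
Every projective Calabi--Yau threefold carries geometrically rigid
stable maps of bounded genus in all large degrees allowed by
divisibility. The same holds for all large classes in a closed subcone
of the interior of the movable cone. The proof rests on a criterion
for lifting the Frobenius cover of a curve, with boundedly many tails
attached, to characteristic zero. The criterion has no ordinarity
hypothesis, and it applies at every large prime.
\end{abstract}

\noindent{\bf Mathematics Subject Classification (2020):} 14J32, 14H10
(Primary); 14D15, 14G17, 32Q45 (Secondary).

\smallskip
\noindent{\bf Key words:} Calabi--Yau threefolds, rigid curves, stable
maps, Frobenius.

\section{Introduction}

\subsection{Overview}
Let $X$ be a Calabi--Yau threefold, that is, a smooth complex
projective threefold with $K_X$ trivial and $H^1(X,\cO_X)=0$. Every
space $\Mbar_g(X,\beta)$ of stable maps has expected dimension zero.
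The obvious curves on $X$ are complete intersections. They move in
large families, and their genus grows faster than their degree.

\medskip
{\bf Question}\ \ {\sl Does every $X$ carry rigid curves of arbitrary
large degree and bounded genus?}

\subsection{Statements}
Theorem~\ref{thm:main} answers this affirmatively. Let $\cK$ be a
closed cone which, apart from its vertex, lies in the interior of the
movable cone of curves. Then there is a $g_0$ such that {\sl all but
finitely many classes of one-cycles in $\cK$ are represented by
geometrically rigid stable maps of genus at most~$g_0$.} These maps are
birational on all components except some of bounded total degree. In
particular, every large integer is the degree of such a map with
respect to a given primitive polarization. If rigidity is dropped, the
movable cone can be replaced by the whole cone of curves
(Corollary~\ref{cor:cone}).

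The main tool is Theorem~\ref{thm:lift}. In characteristic $p$,
composing a curve $C\subset X$ with Frobenius multiplies its degree by
$p$ and preserves its genus. We attach tails, chosen from a finite list
independent of $p$, so that the result lifts to a rigid curve in
characteristic zero. The difficulty is to do this for {\sl every} large
$p$, since the deformations of the Frobenius cover depend on
Hasse--Witt matrices over which we have no control. We therefore do not
try to make the cover rigid in characteristic $p$. We use tails which
move, divide the equation contributed by each by the smoothing
parameter of its node, and show that the divided system has finitely
many solutions. The tails are built in Section~\ref{sec:finite}.
Vinogradov's three primes theorem then leads from prime degrees to all
degrees.

Earlier results concern general members of particular families. Rigid
rational curves on the general quintic were found by Clemens \cite{Cl}
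and Katz \cite{Ka}. Our starting point is the paper of Kley \cite{Kl} on
geometrically rigid curves of arbitrary degree and bounded genus in
general complete intersection threefolds. His method was reworked and
extended by Knutsen \cite{Kn} and Yu \cite{Yu}. Zahariuc \cite{Za}
treated all genera on the very general quintic, and Ran \cite{Ra}
obtained smooth rigid curves of all genera on general threefolds of
types $(5)$ and $(2,4)$. These proofs degenerate $X$, whereas ours
requires no description of $X$ and no generality assumption.

Theorem~\ref{thm:main} implies that $X$ is not algebraically hyperbolic
in the sense of Demailly \cite{De}. The weaker statement that $X$ is
not Kobayashi hyperbolic is a special case of the recent analytic
result \cite{OAI}, which produces entire curves.

The theorem has two limitations. The curves obtained in an arbitrary
class are reducible, and $g_0$ is large and depends on $X$. In
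particular, we do not prove the conjecture that $X$ contains a rational
curve when it is simply connected.

\subsection{Acknowledgment of sources}
Raising the degree by Frobenius is Mori's idea \cite{Mo}. Lifting
isolated stable maps from characteristic $p$, and adding components to
make them isolated, comes from work of Bogomolov--Hassett--Tschinkel
\cite{BHT} and Li--Liedtke \cite{LL} on K3 surfaces. Attaching curves
to kill cohomology of the normal bundle is familiar from \cite{GHS}.
Local equations divisible by smoothing parameters occur in Hu--Li
\cite{HL}, and the section $\theta$ below is modelled on the operator
$dF/p$ of Deligne--Illusie \cite{DI}.

\subsection{Conventions and Terminology}\label{sec:term}
Threefolds are smooth and projective over the base and carry a nowhere
vanishing $3$-form $\vol$. A {\sl curve} in $X$ is a map
$f\colon\Gamma\to X$ from a proper nodal curve, possibly disconnected.
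It is {\sl immersed} if $f$ is unramified. In that case its normal
bundle $N_\Gamma$ has rank two and determinant $\omega_\Gamma$, so
$h^0(N_\Gamma)=h^1(N_\Gamma)$. From now on, {\sl rigid} means immersed
with $H^0(N_\Gamma)=0$. Such a curve deforms uniquely with~$X$. A
stable map is {\sl geometrically rigid} if it is an isolated point of
its moduli space, and {\sl unobstructed} if that space is smooth over
the base at it. For stable maps in mixed characteristic see \cite{AO}.

A {\sl crossing} is a pair of smooth points $x,x'$ of $\Gamma$ with the
same image, at which $f$ has linearly independent tangent vectors
$v,v'$. {\sl Gluing} the crossing means identifying the two points to a
node. The {\sl incidence functional} of the crossing, defined up to a
scalar on normal fields $\sigma$, is
\[
\sigma\longmapsto\vol\bigl(v,\sigma(x)-\sigma(x'),v'\bigr).
\]

The maximal ideal of a local ring is denoted by $\m$. We describe
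deformations of a glued curve by plumbing. One deforms the unglued
pointed curve, chooses formal coordinates $z,w$ centred at the two
marked points, and imposes $zw=t$. A deformation of the map over an
Artin ring is given away from the node, and has Laurent expansions
$\sum a_nz^n$ and $\sum b_nw^n$ in \'etale coordinates on $X$. It
extends across the node exactly when
\begin{equation}\label{eq:plumb}
a_0=b_0,\qquad a_{-n}=t^nb_n,\qquad b_{-n}=t^na_n\quad(n\ge1).
\end{equation}

\section{Deforming Frobenius covers with $K$-trivial threefolds}

Let $k$ be an algebraically closed field of characteristic $p\ge3$, let
$W=W(k)$, and let $X$ be a $K$-trivial threefold over $W$. We suppose
that the following curves are given in the special fibre.

\begin{enumerate}
\item[(A)] A smooth connected curve $C\subset X_k$ of genus $g\ge2$,
such that $T_X|_C$ is semistable and has no nonzero section.
\item[(B)] Rigid curves $A_1,\dots,A_m$ with stable sources, the {\sl
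anchors}, which cross $C$ at distinct points $x_i$ with tangent vectors
$v_i$. The curve obtained by gluing all of them to $C$ is rigid.
\item[(C)] At each of $n$ further points of $C$, a collection of $n$
{\sl sliders}. A slider $\gamma$ is an unobstructed immersed curve
$G_\gamma$ with stable source, crossing $C$ at the point $x_\gamma$
with tangent vector $v_\gamma$, such that
\[
H^0(G_\gamma,T_X)=0,\qquad H^0(N_{G_\gamma})=k\sigma_\gamma,
\]
and such that the covector
$\ell_\gamma=\vol(v_\gamma,\sigma_\gamma,\cdot)$ at $x_\gamma$ is
nonzero on the tangent line of~$C$. Among the sliders at any one point,
every three $v_\gamma$ are independent, as are every three
$\ell_\gamma$.
\end{enumerate}

Let $F\colon C'\to C$ be the relative Frobenius. We identify the points
of $C'$ with those of $C$. For a set $S$ of sliders at distinct points,
let $\Gamma_S\to X_k$ be the stable map obtained by attaching to $C'$
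all the anchors and the sliders in~$S$.

\begin{thm}\label{thm:lift}
There is an integer $n_0(g,m)$, independent of $p$ and $X$, with the
following property. If {\rm(A)--(C)} hold with $n\ge n_0(g,m)$, then
for some $S$ the map $\Gamma_S\to X_k$ lifts, over a finite extension
of $W$, to a stable map which is geometrically rigid in the generic
fibre of~$X$.
\end{thm}

\subsection{Proof}
We use two general lemmas on gluing, \ref{lem:res} and \ref{lem:glue},
which are proved at the end of the section.

Put $\cF=F^*(T_X|_C)$, with its canonical connection $\nabla$, and
$\omega=\omega_{C'}$. The Frobenius pull-back of a semistable bundle of
rank $r$ satisfies $\mu_{\max}-\mu_{\min}\le(r-1)(2g-2)$; see \cite{SB}
or \cite[Theorem~3.1]{Su}. Line subbundles of $\cF$ and $\cF^\vee$
therefore have degree at most $4g-4$. For an effective divisor $\Delta$
it follows that
\begin{equation}\label{eq:zeros}
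\begin{gathered}
\text{a nonzero section of $\cF\otimes\omega(2\Delta)$ or
$\cF^\vee\otimes\omega(2\Delta)$}\\
\text{has at most $2\deg\Delta+6g-6$ zeros.}
\end{gathered}
\end{equation}
This bound is the source of the uniformity in $p$.

We also need a remark on Frobenius. Consider a deformation, over an
Artin local $W$-algebra $B$, of the curve $C'$ with some marked points
and of its map to $X$. Let $s=(s_j)$ be the moduli of the pointed
curve. Then:
\begin{equation}\label{eq:frob}
\parbox{0.82\textwidth}{If the differential of the map vanishes, then
$pB=0$, and the map descends to a deformation of $C\to X$ whose pointed
source has moduli $s^p=(s_j^p)$.}
\end{equation}
Indeed, in a local expansion $\sum a_nz^n$ some component of $a_p$ is a
unit, and $pa_p=0$. So $pB=0$, and functions with zero differential
come from the Frobenius twist of the curve. Conversely, this twist is
trivial over $k[[s]]/(s^p)$, so relative Frobenius defines a
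deformation of $C'\to X$ over that ring. We call it the {\sl Frobenius
family}.

\step{Step 1. A linear problem.}
Let $W[[s']]$ be the deformation ring of $(C',x_1,\dots,x_m)$. Put
\[
J_1=(p,s'^p),\qquad B_1=W[[s']]/\m J_1,\qquad \bar J_1=J_1/\m J_1,
\]
so that $\dim_k\bar J_1=3g-2+m$. Each anchor lifts uniquely to $W$. At
$x_i$ choose \'etale coordinates on $X$ in which the branch of the
lifted anchor is an axis. Fix coordinates at the $x_\gamma$ as well,
and at one further point $\infty\in C'$.

As $C'\setminus\infty$ is affine, the restriction to it of the
Frobenius family lifts to a map $\phi$ over $B_1$. We can arrange that
$\phi$ sends each marked point $x_i$ into the axis just chosen. Both
the differential $d\phi$ and the polar part $o$ of $\phi$ at $\infty$
have coefficients in $\bar J_1$.

Let $\cF_\eta$ be the space of rational sections of $\cF$. Let $\cG_S$
be the bundle which agrees with $\cF$ except for the stalks
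\[
\cO z^{-1}v_i+z\cF\ \text{ at }x_i,\qquad
\cO z^{-1}v_\gamma+\cF\ \text{ at }x_\gamma\quad(\gamma\in S).
\]
Here vectors are extended as constants in the chosen coordinates; such
extensions are horizontal. We have $\chi(\cG_S)=3(1-g)-m+|S|$. To a
pair $(\mu,\alpha)\in\bar J_1^\vee\oplus\cF_\eta$ associate the
rational section
\[
\theta=\mu(d\phi)+\nabla\alpha
\]
of $\cF\otimes\omega$. Let $\theta_\gamma$ be its coefficient of
$z^0dz$ at $x_\gamma$. Define
\[
\Psi_S\colon\bar J_1^\vee\oplus\cF_\eta\longrightarrow
\bigoplus_{x\in C'}\cF_\eta/\cG_{S,x}\ \oplus\ k^S,\qquad
(\mu,\alpha)\longmapsto
\bigl(\alpha+\mu(o),(\ell_\gamma(\theta_\gamma))_{\gamma\in S}\bigr),
\]
where $\mu(o)$ is added only at $\infty$. The index of $\Psi_S$ is
$\dim\bar J_1+\chi(\cG_S)-|S|=1$.

Let $V(S)=\ker\Psi_S$. On $V(S)$ we have the functional
$\lambda=\mu(p)$ and, for each $\gamma\in S$, the coefficient
$\tau_\gamma$ of $v_\gamma/z$ in $\alpha$. The restriction of $\Psi_S$
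to $\lambda=0$ has index zero. Call its kernel $V_0(S)$. Finally, let
$\Delta_S$ be the sum of the $x_i$ and the $x_\gamma$ with
$\gamma\in S$.

We claim that
\begin{equation}\label{eq:inj}
\theta\colon V(S)\longrightarrow H^0(\cF\otimes\omega(2\Delta_S))
\quad\text{is injective.}
\end{equation}
The section $\theta$ is regular at $\infty$ because the polar parts
cancel. Suppose $\theta=0$. Then $\alpha$ has no pole on $\Delta_S$. If
$\mu=0$, then $\alpha$ is a horizontal global section of $\cF$. It
descends to $T_X|_C$, so it vanishes by (A). If $\mu\ne0$, then
$\phi+\alpha$ is a deformation of $C'\to X$ over $B=B_1/\ker\mu$. It
has zero differential and sends the marked points to the anchors. By
\eqref{eq:frob}, $pB=0$ and we get a deformation of the rigid curve
in~(B). This deformation is trivial, so $s'^p=0$ in $B$. Hence
$J_1B=0$, contradicting $\mu\neq0$.

\step{Step 2. Choice of the sliders.}
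We show that, for $n$ large in terms of $g$ and $m$, there is a set $S$
with $|S|>4g-4$ such that
\begin{equation}\label{eq:choice}
\dim V(S)=1,\quad\text{and $\lambda$ and all $\tau_\gamma$,
$\gamma\in S$, are nonzero on $V(S)$.}
\end{equation}

Let $\gamma$ be a slider with $x_\gamma\notin\Delta_S$. By definition,
\begin{equation}\label{eq:row}
V(S\cup\gamma)\cap\ker\tau_\gamma
=\{u\in V(S):\ell_\gamma(\theta(u)(x_\gamma))=0\}.
\end{equation}
If $\dim V(S)>1$, there is a nonzero functional on the cokernel of
$\Psi_S$. The target of $\Psi_S$ is a quotient of
$\bigoplus_x\cF_\eta/\cF(-2\Delta_S)_x$, compatibly with the maps from
$\cF_\eta$. We thus obtain a nonzero functional on
$H^1(\cF(-2\Delta_S))$. By Serre duality it is the residue pairing with
a section
\[
0\ne\xi\in H^0(\cF^\vee\otimes\omega(2\Delta_S)).
\]
For $u\in V(S\cup\gamma)$, the element $\Psi_S(u)$ is the polar part
$\tau_\gamma(u)v_\gamma/z$ at $x_\gamma$. Therefore
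\begin{equation}\label{eq:col}
\xi(x_\gamma)(v_\gamma)\ne0\quad\Longrightarrow\quad
\tau_\gamma=0\text{ on }V(S\cup\gamma).
\end{equation}
If $V_0(S)\ne0$, the same argument gives a section $\xi_0$ for which
\eqref{eq:col} holds with $V_0$ in place of $V$.

For each $S$, fix a nonzero section in $\theta(V(S))$. Fix $\xi$ if
$\dim V(S)>1$. If $V_0(S)\ne0$, fix $\xi_0$ and a nonzero section in
$\theta(V_0(S))$. Call $\gamma$ {\sl good for $S$} if
$x_\gamma\notin\Delta_S$ and each of these at most four sections pairs
nontrivially at $x_\gamma$ with $\ell_\gamma$ or $v_\gamma$, as
appropriate. For good $\gamma$, statements \eqref{eq:row} and
\eqref{eq:col} give:
\begin{enumerate}
\item[(i)] if $\dim V(S)>1$, then $\dim V(S\cup\gamma)=\dim V(S)-1$;
\item[(ii)] if $\dim V(S)=1$, then $\tau_\gamma$ is injective on
$V(S\cup\gamma)$, and this space is a line because the index is $1$;
\item[(iii)] if $V_0(S)\ne0$, then
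$\dim V_0(S\cup\gamma)=\dim V_0(S)-1$.
\end{enumerate}

By \eqref{eq:zeros} and \eqref{eq:inj}, we have
$\dim V(\emptyset)\le\kappa:=3(2m+6g-5)$. For $|S|\le\kappa$, each of
the fixed sections vanishes at no more than $c:=2(m+\kappa)+6g-6$
points. At any other point outside $\Delta_S$ it pairs to zero with at
most two sliders, by (C). So a proportion at most $(4c+8+\kappa)/n$ of
the $n^2$ sliders fail to be good for~$S$. Take
\[
n_0>(\kappa+1)2^\kappa(4c+8+\kappa),
\]
and choose $\kappa+1$ sliders independently at random. With positive
probability they lie at distinct points and each is good for every
subset of the others. Let $S^+$ be such a set.

By (i) and (ii), $V(S)$ is a line for every $S\subset S^+$ with
$|S|\ge\kappa-1$. If $|S|\ge\kappa$, then (ii) applied to
$S\setminus\gamma$ shows that each $\tau_\gamma$ is nonzero on $V(S)$.
Take $S\subset S^+$ of size $\kappa$. If $V_0(S)=0$, then $S$ satisfies
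\eqref{eq:choice}. Otherwise $V_0(S)$ is a line, and $S^+$ satisfies
\eqref{eq:choice} by~(iii).

\step{Step 3. Dividing the equations.}
Fix $S$ as in Step~2 and write $f\colon\Gamma\to X_k$ for $\Gamma_S$. A
section of $f^*T_X$ vanishes on the sliders by (C), and on the anchors
because they are rigid with stable source. On $C'$ it then has more
than $4g-4$ zeros. Hence
\[
H^0(\Gamma,f^*T_X)=0,\qquad h^1(\Gamma,f^*T_X)=h:=3p_a(\Gamma)-3.
\]
The deformation ring of $\Gamma$ is $R=W[[s,y,t]]$, of dimension $h+1$.
Here $s$, which extends $s'$, gives the moduli of $(C',\Delta_S)$, and
$y$ gives those of the pointed anchors and sliders. The variables $t$
are the plumbing parameters at the nodes on~$C'$.

We relax the deformation problem for $f$. For each $\gamma\in S$,
adjoin a variable $e_\gamma$ and choose a vector $\nu_\gamma\in W^3$
with $\ell_\gamma(\nu_\gamma)\equiv1$. At that node, let $z$ be the
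coordinate on $C'$, and replace the equation $b_{-1}=t_\gamma a_1$ of
\eqref{eq:plumb} by
\[
b_{-1}=t_\gamma a_1+e_\gamma\nu_\gamma.
\]
The linearization is unchanged. Along a small extension of Artin
$R[[e]]$-algebras, solutions lift locally, and the lifts form a torsor
under $f^*T_X$. (Near a node, lift on a punctured affine neighbourhood
and correct the polar and constant terms.) So the relaxed problem is
pro-represented by a quotient $Q$ of $R[[e]]$ by at most $h$ equations.
The deformation ring of $f$ is $Q/(e)$.

Let $J=(p,s^p,y,t,e)\subset Q$. The Frobenius family on $C'$, together
with constant anchors and sliders, is a solution over $k[[s]]/(s^p)$.
So $Q/J=k[[s]]/(s^p)$, and modulo $J$ the universal solution is this
one. In particular $a_1,a_2\in J$ at each node on $C'$, since $p\ge3$.

We claim that in $Q$
\begin{equation}\label{eq:divide}
e_\gamma=t_\gamma q_\gamma,\qquad\text{where}\quad
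q_\gamma\equiv-\ell_\gamma(a_1)\pmod{\m J}.
\end{equation}
Let $\fa$ be the ideal generated by the polar coefficients $b_{-n}$ on
$G_\gamma$. Then $\fa\subset t_\gamma J+(e_\gamma)$, and
$b_{-n}=t_\gamma^na_n$ has components in $t_\gamma\m J$ for $n\ge2$.
Apply Lemma~\ref{lem:res} to $G_\gamma$ and $\sigma_\gamma$ over all
Artin quotients of $Q$. It gives
\[
t_\gamma\ell_\gamma(a_1)+e_\gamma\in t_\gamma\m J+\m e_\gamma,
\]
and \eqref{eq:divide} follows. Put
\[
Q'=Q/(q_\gamma:\gamma\in S).
\]
This is a quotient of the deformation ring of $f$. It is defined by at
most $h+|S|$ equations in a regular local ring of dimension $h+|S|+1$.
Hence $\dim Q'\ge1$.

\step{Step 4. Conclusion.}
Put $\bar Q=Q'/\m JQ'$ and $\bar J=J\bar Q$. Since $Q'/JQ'$ is Artinian
and $Q'$ is not, Nakayama's lemma gives $\bar J\ne0$. Over $\bar Q$,
the universal map on $C'$ differs from the pull-back of $\phi$ by a
rational section $\alpha$ of $\cF\otimes\bar J$. This section is
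regular away from $\Delta_S$ and $\infty$, and has polar part $-o$ at
$\infty$.

In $\bar Q$ we have $J^2=0$ and $e=0$. At each node on $C'$ it follows
that $b_{-n}=0$ for $n\ge1$, that $a_{-n}=0$ for $n\ge2$, and that
$a_{-1}=tv$, where $v$ is $v_i$ or $v_\gamma$. The map on each anchor
is thus regular, so it is the unique deformation of that anchor.
Consequently $a_0=b_0$ lies on the chosen axis at $x_i$. This shows
that $\alpha$ lies in $\cG_S\otimes\bar J$ along $\Delta_S$. The
differential of the universal map is $d\phi+\nabla\alpha$. Its
coefficient of $z^0dz$ at $x_\gamma$ is $a_1$, and $\ell_\gamma(a_1)=0$
in $\bar Q$ by \eqref{eq:divide}. We obtain a linear map
\begin{equation}\label{eq:compare}
\bar J^\vee\longrightarrow V(S),\qquad
\mu\longmapsto(\mu|_{\bar J_1},\mu(\alpha)).
\end{equation}
Under it, $\lambda$ and $\tau_\gamma$ become evaluation at $p$ and at
$t_\gamma$.

The map \eqref{eq:compare} is injective. Suppose $\mu$ is in its
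kernel, and put $B=\bar Q/\ker\mu$. Over $B$, all $t$ vanish and the
map on $C'$ has zero differential. By \eqref{eq:frob}, $pB=0$, and we
obtain a deformation of the curve formed by gluing the anchors and the
sliders in $S$ to $C$ itself. That curve is rigid by (B), (C) and
Lemma~\ref{lem:glue}. Hence $s^p=y=0$ in $B$. Thus $JB=0$ and $\mu=0$.

By \eqref{eq:choice}, $\bar J$ is now a line, spanned by $p$ and also
by each $t_\gamma$. Nakayama's lemma gives
\[
JQ'=pQ'=t_\gamma Q'\qquad(\gamma\in S).
\]
So $Q'/p$ is Artinian and $Q'$ is finite over $W$. As $\dim Q'\ge1$,
the Artin ring $Q'[1/p]$ is nonzero. The $t_\gamma$ are invertible in
it. By \eqref{eq:divide}, $\Spec Q'$ coincides with $\Spec Q/(e)$ on
the open set where the $t_\gamma$ are invertible. The points of
$\Spec Q'[1/p]$ are therefore isolated in the generic fibre of the
space of stable maps.\qed

\medskip
The two lemmas used above hold over a field, over $W$, or over any
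complete local base.

\begin{lem}\label{lem:res}
Let $f\colon G\to X$ be an immersed curve with smooth marked points
$y_i$. Consider a deformation, over an Artin ring $B$, of the pointed
curve and of the restriction of $f$ to the complement of the marked
points. Let $\sum b_{i,n}w^n$ be the expansion at $y_i$, and let $\fa$
be the ideal generated by the components of the $b_{i,n}$ with $n<0$.
Assume that $G$ is unobstructed or that $B=k[\varepsilon]$. Then for
every $\sigma\in H^0(N_G)$,
\[
\sum_i\Res_{y_i}\vol\Bigl(df,\sigma,\sum_{n<0}b_{i,n}w^n\Bigr)=0
\quad\text{in }\fa/\m\fa.
\]
\end{lem}

\subsection{Proof}
Modulo $\fa$, the map extends across the marked points. By assumption,
the resulting deformation of $G\to X$ lifts to $B/\m\fa$. Away from the
marked points, this lift differs from the given deformation by a
section $\nu$ of $N_G\otimes\fa/\m\fa$. The polar part of $\nu$ at
$y_i$ is the image of $\sum_{n<0}b_{i,n}w^n$. Apply the residue theorem
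to the section $\sigma\wedge\nu$ of $\omega_G\otimes\fa/\m\fa$.\qed

\begin{lem}\label{lem:glue}
Let $G$ be an immersed curve and $\Gamma$ a disjoint union of stable
maps, possibly empty. Glue $G\sqcup\Gamma$ along disjoint crossings.
Suppose that their incidence functionals are independent on $H^0(N_G)$,
where sections are extended by zero to~$\Gamma$.
\begin{enumerate}
\item[\rm(a)] If $\Gamma$ is empty, then $H^0(N)$ of the glued curve is
the common kernel of the functionals.
\item[\rm(b)] If $G$ is unobstructed, then the new nodes persist in
every deformation, and the deformation space of the glued curve is
smooth over that of $\Gamma$. Its relative dimension is that of the
common kernel. If the functionals form a basis, the two deformation
spaces are isomorphic.
\end{enumerate}
\end{lem}

\subsection{Proof}
Call the functionals $\varphi_i$ and the plumbing parameters $t_i$.
Apply Lemma~\ref{lem:res} to a deformation of the glued curve, taken
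over $k[\varepsilon]$ in case (a). Each new node has a branch on $G$,
and both of its branches are unramified. So \eqref{eq:plumb} gives
$\fa=(t_1,t_2,\dots)$, and the residue relation reads
$\sum t_i\varphi_i(\sigma)=0$ in $\fa/\m\fa$. By independence,
$\fa=\m\fa$, so $\fa=0$.

A deformation of the glued curve is thus a deformation of the pointed
curve $G\sqcup\Gamma$ in which paired points have equal images. Of the
three equations for each pair, two determine the positions of the two
points. The third has derivative $\varphi_i$ along $H^0(N_G)$. Both
assertions follow.\qed

\section{Rigid curves over finite fields}\label{sec:finite}

In this section $k$ is the algebraic closure of a finite field, and $X$
is a $K$-trivial threefold over $k$ with $H^1(\cO_X)=H^0(T_X)=0$. Let
$L$ be at least the third power of a very ample bundle, and assume that
\begin{equation}\label{eq:van}
H^i(L^{-j})=0,\qquad H^i(T_X\otimes L^{-i})=0\qquad(i,j\in\{1,2\}).
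\end{equation}
Put $U=H^0(X,L)$. Let $\cD$ be the set of smooth complete intersections
of two members of $|L|$, from which any finite number of curves may be
discarded.

If $D\in\cD$ is defined by the pencil $\Lambda\subset U$, then
$\omega_D=L^2|_D$ and $N_D=\Lambda^\vee\otimes L|_D$. The Koszul
complex gives $H^0(D,L)=U/\Lambda$ and $H^0(D,T_X)=0$. So $H^0(N_D)$ is
the tangent space of the Grassmannian of pencils, and $D$ is
unobstructed. By Bertini's theorem, any subscheme of length two lies on
a member of~$\cD$.

\begin{thm}\label{thm:anchor}
Let $x\in X$, let $0\ne v\in T_xX$, and let $r\ge1$. There is a
connected rigid curve, whose components are \'etale covers of members
of $\cD$, with $r$ smooth points that map to $x$ with tangent
direction~$v$.
\end{thm}

\subsection{Proof}
Every $D\in\cD$ has connected \'etale covers $\widetilde D$ of
arbitrarily large degree with $H^0(N_{\widetilde D})=H^0(N_D)$. To see
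this, let $g$ be the genus of $D$. Since $\deg L|_D=g-1$, the
$\zeta\in\Pic^0D$ with $H^0(L\otimes\zeta)\ne0$ form a divisor. For a
large prime $M$, this divisor contains $O(M^{2g-2})$ points of order
$M$. There are at least $M^{2g-1}$ subgroups of order $M$, so one of
them meets the divisor only at the origin. It defines the required
cyclic cover.

Choose $D_0\in\cD$ tangent to $v$ at $x$, and a large finite field
$\FF$ over which $X$, $L$ and $D_0$ are defined. By
Lemma~\ref{lem:incidence} below, the incidence functionals of crossings
between members of $\cD(\FF)$ span the dual of
$\bigoplus_{D\in\cD(\FF)}H^0(N_D)$. Select crossings whose functionals
form a basis. Replace each $D$ by a cover $\widetilde D$ of degree so
large that these crossings lift to disjoint crossings, leaving $r$
unused points of $\widetilde D_0$ over $x$. By Lemma~\ref{lem:glue}(a),
the glued curve is rigid. Take its connected component containing
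$\widetilde D_0$.\qed

\medskip
We call any curve provided by Theorem~\ref{thm:anchor} an anchor.

\begin{cor}\label{cor:parts}
\begin{enumerate}
\item[\rm(a)] {\rm(Pinning)} Every immersed curve $Y$ crosses anchors
at distinct points so that the incidence functionals form a basis of
$H^0(N_Y)^\vee$. The glued curve is rigid.
\item[\rm(b)] {\rm(Bridges)} Given two immersed curves, some $D\in\cD$
crosses each of them once, and crosses some anchors, so that the
incidence functionals form a basis of $H^0(N_D)^\vee$. The crossing
points on the two given curves can be taken general.
\item[\rm(c)] {\rm(Sliders)} Let $v\in T_xX$ and $\ell\in T_x^\vee X$
be nonzero, with $\ell(v)=0$. There is an unobstructed immersed curve
$G$ with stable source, tangent to $v$ at a smooth point over $x$, such
that $H^0(G,T_X)=0$, $H^0(N_G)=k\sigma$ and
$\vol(v,\sigma,\cdot)=\ell$.
\end{enumerate}
Anchors, bridges and sliders have classes which are multiples of
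$c_1(L)^2$.
\end{cor}

\subsection{Proof}
(a) A nonzero normal field is nonzero at a general point. It is not
killed by the functional of an anchor with general direction at that
point. Add anchors one at a time, and apply Lemma~\ref{lem:glue}(a).

(b) Take a general $D$ through a general point of each curve. The two
functionals are independent because $L$ separates points. Complete them
to a basis as in~(a).

(c) Take $D$ tangent to $v$ at $x$. A general $\sigma\in H^0(N_D)$ with
$\vol(v,\sigma(x),\cdot)=\ell$ is nowhere zero. If $\sigma'$ is not a
constant multiple of $\sigma$, then $\sigma\wedge\sigma'$ is nonzero at
a general point $x'\in D$. The functional of an anchor tangent to a
lift of $\sigma(x')$ kills $\sigma$ but not $\sigma'$. Add such anchors
until the common kernel is $k\sigma$, and apply Lemma~\ref{lem:glue}.
The vanishing of $H^0(G,T_X)$ holds on $D$ and on each anchor
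separately.\qed

\medskip
It remains to prove the lemma used for Theorem~\ref{thm:anchor}. It is
an infinitesimal form of the fundamental theorem of projective
geometry.

\begin{lem}\label{lem:incidence}
Let $\FF$ be a sufficiently large finite field of definition of
$(X,L)$. If a family of normal fields $\sigma_D\in H^0(N_D)$,
$D\in\cD(\FF)$, is killed by the incidence functionals of all crossings
over $k$, then every $\sigma_D$ is zero.
\end{lem}

\subsection{Proof}
``Bounded'' will mean bounded independently of $\FF$. The Bertini
conditions below vary in families of finite type, so they hold outside
hypersurfaces of bounded degree. They can therefore be met over~$\FF$.

\step{Step 1. A vector at each rational point.}
Let $x\in X(\FF)$. Each $D\in\cD(\FF)$ through $x$ defines an affine
line $\sigma_D(x)$ in $T_xX$, parallel to $T_xD$. By hypothesis, two of
these lines with different directions meet. Hence three with
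independent directions are concurrent. Fix three such lines, with
common point $v(x)$. The direction of any other line is independent of
two of the three, so that line also passes through $v(x)$. Thus
$\sigma_D(x)=v(x)\bmod T_xD$ for all $D\in\cD(\FF)$ through~$x$.

\step{Step 2. A deformation of each smooth surface.}
Let $s\in U(\FF)$ define a smooth surface $\Sigma$. For each
$D\in\cD(\FF)$ on $\Sigma$, put $u_D=ds(\sigma_D)\in H^0(D,L)$. Where
two such curves meet transversally, these sections agree.

Choose transversal $D_1,D_2\subset\Sigma$. Since
$H^1(\Sigma,L^{-1})=H^1(\cO_X)=0$, the section of $L$ on $D_1\cup D_2$
given by $u_{D_1},u_{D_2}$ extends to some $\delta(s)\in U$. If $D$
meets $D_1\cup D_2$ in $2L^3$ distinct points, then $u_D-\delta(s)$ has
more zeros than its degree allows, so it vanishes. An arbitrary $D$
meets the union of two general such curves in $2L^3$ distinct points.
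So $u_D=\delta(s)|_D$ for every $D\in\cD(\FF)$ on $\Sigma$. In
particular,
\[
ds(v(x))=\delta(s)(x)\qquad\text{for all }x\in\Sigma(\FF).
\]

\step{Step 3. The vectors come from a linear vector field.}
Choose a general basis $u_0,u_1,\dots$ of $U$ over $\FF$, and define an
endomorphism $A$ of $U$ by $Au_i=\delta(u_i)$. View $A$ as a vector
field on the ambient projective space of $X$, so that $ds(A)=As$ along
$s=0$. Put $w=v-A$.

Let $s=u_i-au_j$, with $i\ne j$ and $a\in\FF$, define a smooth surface.
On the curve $D=\{u_i=u_j=0\}$, the expression $ds(\sigma_D)$ is linear
in $s$. So $\delta(s)-As$ vanishes on $D$, and lies in the span of
$u_i,u_j$. It follows that the derivative of $u_i/u_j$ along $w(x)$
depends only on the value $a=(u_i/u_j)(x)$, for $a$ outside a bounded
set.

Put $y_i=u_i/u_0$. For distinct $i,j\ge1$, write the logarithmic
derivatives of $y_i$ and $y_i/y_j$ along $w$ as $\psi_i(y_i)$ and
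$\psi_{ij}(y_i/y_j)$. For $(a,b)\in\FF^2$ outside a plane curve of
bounded degree, the fibre $\{y_i=a,\ y_j=b\}$ has a rational point by
Weil's bound. Hence, outside such a curve,
\[
\psi_i(a)-\psi_j(b)=\psi_{ij}(a/b).
\]
So there is a bounded set $E\subset\FF$ such that, whenever
$c\in\FF^*$ and $a,ca\notin E$,
\[
\psi_i(ca)-\psi_i(a)=\psi_j(cb)-\psi_j(b)
\]
for all but boundedly many $b$. The left side therefore depends only on
$c$, and it defines a homomorphism $\FF^*\to(k,+)$. This homomorphism
is zero, because the order of $\FF^*$ is prime to the characteristic.
Thus $\psi_i$ equals a constant $c_i$ outside~$E$.

It follows that $v$ agrees with the linear vector field
$A+\sum c_iy_i\,\partial/\partial y_i$ at all points of $X(\FF)$
outside a surface $Y$ of bounded degree. This field is tangent to $X$
at those points. By the Lang--Weil estimate, it is tangent to $X$
everywhere. Since $H^0(T_X)=0$, we get $v=0$ outside $Y$.

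If $D\not\subset Y$, then $\sigma_D$ has more than $L^3$ zeros, so it
vanishes. Through every rational point there pass two such curves with
different tangents. Hence $v=0$ on all of $X(\FF)$, and every
$\sigma_D$ vanishes.\qed

\section{Calabi--Yau threefolds}

Let $X$ be a complex Calabi--Yau threefold. Then
$H^0(T_X)=H^0(\Omega_X^2)=0$. Let $N_1(X)$ be the lattice of one-cycles
modulo numerical equivalence. The movable cone
$\Mov(X)\subset N_1(X)_{\mathbf R}$ is the dual of the cone of
pseudo-effective divisors \cite{BDPP}. We say that a closed cone lies
{\sl inside} another cone if its nonzero elements are interior points
of the latter.

\begin{thm}\label{thm:main}
Let $\cK$ be a closed cone inside $\Mov(X)$. There are integers $g_0$
and $d_0$ such that all but finitely many $\beta\in\cK\cap N_1(X)$ are
classes of geometrically rigid stable maps of genus at most $g_0$. Each
of these maps is birational onto its image on every component, except
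for components of total degree at most~$d_0$.
\end{thm}

\subsection{Proof}
\step{Step 1. Curves spanning the cone.}
Call a smooth curve in $X$ {\sl suitable} if it moves, is unobstructed,
and satisfies (A). The bundle $T_X$ is semistable for every
polarization \cite{Mi}. Its restriction to a general complete
intersection of high degree is therefore semistable \cite{Fl}. By the
remarks following \eqref{eq:van}, such a curve is suitable.

The rays of suitable curves accumulate at every ray of $\Mov(X)$.
Indeed, by \cite{LX}, every interior class of $\Mov(X)$ is the positive
product $\langle M^2\rangle$ of a big movable divisor class $M$. This
product is one third of the derivative of the volume function at $M$,
and is continuous in $M$ \cite{BFJ}. We may therefore assume that $M$
is rational and interior to the cone of movable divisors. After
finitely many flops, $M$ becomes a nef class $M'$ on a smooth
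Calabi--Yau threefold $X'$ \cite{Kaw,Ko}. Flops preserve the volume, so
$\langle M^2\rangle$ corresponds to $M'^2$. Perturb $M'$ to an ample
rational class, and take a general complete intersection in a high
multiple of it. This curve misses the flopped locus, so it is a
suitable curve in~$X$.

Choose a sufficiently ample $L$ satisfying \eqref{eq:van}. Choose
suitable curves $C_1,\dots,C_N$, with $[C_1]=c_1(L)^2$, whose classes
span a cone with $\cK$ inside it. These classes generate a subgroup of
finite index in $N_1(X)$, and $N_1(X)$ is generated by classes of
smooth curves \cite{Hi}. Each coset therefore contains a sum of classes
of smooth curves. So it suffices to treat the classes
\[
\beta=\sum_j[Z_j]+\sum_{i=1}^Nk_i[C_i],
\]
where the $Z_j$ are fixed smooth curves and all the integers $k_i$ are
large.

\step{Step 2. A finite supply of rigid curves.}
Spread these data out over an integral scheme $T$, smooth and of finite
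type over $\mathbf Z$. Shrink $T$ so that the properties above hold in
every fibre. On one geometric fibre over a closed point, use
Corollary~\ref{cor:parts} to construct the following.

\begin{enumerate}
\item[(1)] For each $C_i$, anchors and sliders as in (B) and (C), with
$n=n_0$. We discard the $C_i$ from $\cD$, so that none of these has a
component mapping onto $C_i$. Choose $w$ so that, for each $i$, their
total class is at most $w[C_1]$.
\item[(2)] Connected rigid curves, called {\sl hubs}, indexed by
integers $n_1,\dots,n_N$ with $3\le n_i\le r:=3Nw+4$. To make them, pin
$C_i$ with anchors having $r$ branches at each crossing point, as
Theorem~\ref{thm:anchor} allows, and glue $n_i$ copies of $C_i$ to
these same anchors. Pin each $Z_j$. Then connect all the pieces by
bridges, chosen independently of the $n_i$. The class of the hub is
$\sum[Z_j]+\sum n_i[C_i]$ plus a fixed multiple of $[C_1]$.
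\item[(3)] For each $i$, three bridges with their anchors. They run
from the first three copies of $C_i$ in the hub to the first anchor of
$C_i$ in~(1).
\end{enumerate}

Each slider glued to its pinned curve $C_i$ is rigid, and so is each
bridge glued to the rigid curves it crosses. There are finitely many
such configurations. After replacing $T$ by a connected \'etale
neighbourhood, they all extend over $T$. By Lemma~\ref{lem:glue}(b),
the nodes at which the $C_i$, their copies, the sliders and the bridges
are attached persist. The curves $C_i$ may have moved in their
families, but all our conditions are open. After shrinking $T$ they
hold in every fibre. In particular (A)--(C) do. We embed the function
field $K$ of $T$ in $\mathbf C$ so as to recover~$X$.

\step{Step 3. Lifting at every large prime.}
For every large prime $p$, the scheme $T$ has a point over
$\overline{\FF}_p$. Lift it to a map $\Spec W(\overline{\FF}_p)\to T$
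which sends the generic point to the generic point. This is possible
because $T$ is smooth, so \'etale coordinates can be lifted to
algebraically independent Witt vectors.

Theorem~\ref{thm:lift} now gives, for each $i$, a geometrically rigid
stable map $\Gamma_{i,p}$ of class
\[
p[C_i]+b_{i,p}[C_1],\qquad0\le b_{i,p}\le w.
\]
Its genus is bounded independently of $p$. Being isolated, it is
defined over $\overline K$, and we regard it as a map to $X$. Apply
Lemma~\ref{lem:glue}(b) over the Witt vectors to any one of the bridges
in~(3). The bridge lifts to one joining $\Gamma_{i,p}$ to the
corresponding copy of $C_i$ in any given hub, and its incidence
functionals still form a basis.

Let $Y$ be the component of $\Gamma_{i,p}$ whose specialization
contains the Frobenius cover of $C_i$. The other components have
bounded total degree. The cycle defined by $Y$ in $X$ specializes to a
cycle in which $C_i$ has multiplicity exactly $p$. So $Y$ has degree
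$1$ or $p$ over its image. The image has geometric genus at least two,
since its specialization contains $C_i$. By the Hurwitz formula, the
degree is $1$ for large~$p$.

\step{Step 4. All large classes.}
Choose large primes $p_{i1},p_{i2},p_{i3}$ for each $i$, with sum
$P_i$. Join the $3N$ curves $\Gamma_{i,p_{ij}}$ to one hub by their
bridges. These bridges meet the hub on different components. By
Lemma~\ref{lem:glue}(b), applied over $\mathbf C$, the resulting
connected stable map is geometrically rigid. Its genus is bounded
independently of the primes. Its class is
\[
\sum_j[Z_j]+\sum_i(n_i+P_i)[C_i]+(c+b)[C_1].
\]
Here $c$ is a constant, and $b=\sum b_{i,p_{ij}}$ lies in $[0,3Nw]$ and
does not depend on the hub.

By Vinogradov's theorem \cite[Chapter~3]{Va}, a large odd integer $P$
has $\gg P^2/(\log P)^3$ representations as a sum of three primes. Only
$O(P)$ of them involve a prime below a fixed bound. So the $P_i$ can be
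any large odd integers. For $i>1$, take $P_i$ odd with
$k_i-P_i\in\{3,4\}$, and put $n_i=k_i-P_i$. Take $P_1$ odd with
\[
k_1-c-P_1\in\{3Nw+3,\ 3Nw+4\}.
\]
Choose the primes, which determines $b$, and then put
$n_1=k_1-c-P_1-b$. All the $n_i$ lie between $3$ and $r$, and the
corresponding hub gives a map of class $\beta$.\qed

\begin{cor}\label{cor:cone}
Let $X$ be a Calabi--Yau threefold.
\begin{enumerate}
\item[\rm(a)] Let $H$ be an ample class which is primitive modulo
torsion. Every sufficiently large integer is the $H$-degree of a
geometrically rigid stable map to $X$ whose genus is bounded in terms
of $(X,H)$.
\item[\rm(b)] Let $\cK$ be a closed cone inside the cone of curves
$\overline{NE}(X)$. There is a $g$ such that $\Mbar_g(X,\beta)$ is
nonempty for all but finitely many $\beta\in\cK\cap N_1(X)$.
\end{enumerate}
\end{cor}

\subsection{Proof}
(a) By Voisin's theorem \cite{Vo}, every class in $H^4(X,\mathbf Z)$ is
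algebraic. So there is a $\beta_0\in N_1(X)$ of degree one. The class
$H^2$ is interior to $\Mov(X)$. Apply Theorem~\ref{thm:main} to the
classes $kH^2+j\beta_0$ with $0\le j<H^3$.

(b) The cone spanned by $\Mov(X)$ and the rational curves is dense in
$\overline{NE}(X)$. Indeed, a divisor class which is nonnegative on it
is pseudo-effective. If this class were not nef, adding a small ample
class would give an effective class $E$ which is not nef. The cone
theorem for the klt pair $(X,\varepsilon E)$ would then give a rational
curve on which $E$, and hence the original class, is negative.

Every interior class of $\overline{NE}(X)$ can therefore be written as
$\alpha=\alpha'+\sum r_j[R_j]$, with $\alpha'$ interior to $\Mov(X)$,
the $R_j$ rational and $r_j>0$. By compactness, it suffices to treat
classes $\beta$ such that $\beta/t$ is close to a given $\alpha$ for
some large $t$. Theorem~\ref{thm:main} applies to
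\[
\beta-\sum_j\bigl(\lfloor tr_j\rfloor[R_j]+c_1(L)^2\bigr).
\]
For each $j$, join a genus zero cover of $R_j$ of degree
$\lfloor tr_j\rfloor$ to the resulting curve by a complete intersection
of two members of $|L|$. This gives a stable map of class $\beta$ and
bounded genus. A contracted component brings the genus up to a fixed
value~$g$.\qed

\end{document}
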